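\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}
\usepackage[margin=25mm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Oo}{\mathrm{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Galois periods of symplectic groups and the theta correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields. We compute the dimension of the space of $\Sp_{2n}(F)$-invariant linear forms on every tempered representation, and on every standard module, of $\Sp_{2n}(E)$. As an application, we compare distinction on the two sides of the theta correspondence with no hypothesis on first occurrence.
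\end{abstract}
\maketitle
\subsection*{Key words} distinction problems, the Prasad conjecture, endoscopy, theta lifts
\subsection*{MSC} 22E50$\cdot$11F70$\cdot$11F27
\tableofcontents

\section{Introduction}
Let $F$ be a finite extension of $\mathbb{Q}_p$. Let $E=F[\xi]$, with $\xi^2\in F$, be a quadratic field extension with nontrivial automorphism $\sigma$. Choose a nontrivial character $\psi$ of $F$ and put $\psi_0(e)=\psi(tr_{E/F}(\xi e))$. For a smooth representation $\pi$ of $\Sp_{2n}(E)$, put
\[m(\pi)=\dim\Hom_{\Sp_{2n}(F)}(\pi,\C),\]
and call $\pi$ distinguished if $m(\pi)\neq0$. Prasad \cite{Pr} conjectured that $m(\pi)$ is governed by the extensions of the $L$-parameter of $\pi$ to the Weil--Deligne group $WD_F$. Lu \cite[Theorem 1.2]{Lu} showed that a tempered $\pi$ is distinguished if and only if its theta lift is, under hypotheses on first occurrence. His theorem does not say which $\pi$ are distinguished.

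This paper has three aims:
\begin{itemize}
\item to compute $m(\pi)$ for all tempered $\pi$, and for all standard modules (\S\S\ref{sec:endo}--\ref{sec:temp});
\item to remove the first occurrence hypotheses from Lu's theorem (\S\ref{sec:theta});
\item to decide the conjecture made in \cite[\S4]{Lu} (\S\ref{sec:theta}).
\end{itemize}

Let $\phi=\bigoplus a_\delta\,\delta:WD_E\to\SO_{2n+1}(\C)$ be an $L$-parameter, with distinct irreducible summands $\delta$. Let $A_\phi$ be the $\mathbb{F}_2$-vector space with a basis $\{e_\delta\}$ indexed by the orthogonal summands. The $L$-packet consists of representations $\pi(\phi,\eta)$, where $\eta$ runs over the characters of $A_\phi$ trivial on $z_\phi=\sum a_\delta e_\delta$. We normalize this labelling by the Whittaker datum given by $\psi_0$ and a pinning defined over $F$. Let $M(\phi,\eta)$ be the standard module with Langlands quotient $\pi(\phi,\eta)$. The two coincide when the packet is tempered or, more generally, generic.

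Recall from \cite{GGP} that $\phi$ is conjugate-orthogonal when $a_\delta=a_{\delta^{\sigma\vee}}$ for all $\delta$ and $a_\delta$ is even for all conjugate-symplectic $\delta$. For a summand $\delta\cong\delta^\sigma$ of multiplicity $a$, put
\[c(\delta)=\begin{cases}
2^{a/2}&\text{if $\delta$ is not orthogonal};\\
2^{a/2-1}&\text{if $\delta$ is orthogonal and conjugate-symplectic};\\
2^{(a+1)/2}&\text{if $\delta$ is orthogonal and conjugate-orthogonal, and $a$ is odd};\\
3\cdot2^{a/2-1}&\text{if $\delta$ is orthogonal and conjugate-orthogonal, and $a$ is even}.
\end{cases}\]

\begin{thm}\label{main}
The module $M(\phi,\eta)$ is distinguished if and only if
\begin{enumerate}[(a)]
\item $\phi$ is conjugate-orthogonal, and
\item every orthogonal summand $\delta$ satisfies $\eta(e_\delta)=\eta(e_{\delta^\sigma})$, and satisfies $\eta(e_\delta)=1$ if it is also conjugate-orthogonal.
\end{enumerate}
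In that case
\[m(M(\phi,\eta))=\frac12\prod_{\delta\subset\phi,\ \delta\cong\delta^\sigma}c(\delta).\]
\end{thm}

Conditions (a) and (b) say that $\phi$ has an extension to $WD_F$ on whose centralizer $\eta$ is trivial. This is Prasad's criterion. If $\phi$ is discrete with $l$ Galois invariant summands, the multiplicity is $2^{l-1}$, the number of extensions, as Prasad predicted.

Low rank cases were treated by Anandavardhanan--Prasad \cite{AP} and Lu \cite{Lu19}. Matringe--Offen \cite{MO} studied representations induced from cuspidal ones. The closest earlier result is due to Beuzart-Plessis and Wan \cite{BW}. For discrete $\phi$ they proved that (a) is necessary, and they computed the \emph{sum} of the multiplicities over the packet when \emph{all} summands of $\phi$ are Galois invariant. We use their theorem and the integral formula of \cite{BP18} as inputs. What we add is the multiplicity of each member of a packet, the discrete parameters with non-invariant summands, and the non-discrete parameters. The idea of treating invariant forms as a module over a ring of unramified twists is taken from \cite{BP22}. We also use Arthur's classification \cite{Ar13}, and our results depend on it.

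For a tempered representation $\tau$ of $\Sp_{2n}(E)$, let $\theta^{r,r}(\tau)$ be its theta lift to the split group $\Oo_{r,r}(E)$ with respect to $\psi_0$. Call a representation of $\Oo_{r,r}(E)$ distinguished if it is $\Oo(V)$-distinguished for some $2r$-dimensional quadratic space $V$ over $F$ with $V\otimes_FE$ split.

\begin{thm}\label{theta}
Let $\tau$ be any irreducible tempered representation of $\Sp_{2n}(E)$.
\begin{enumerate}[(i)]
\item $\tau$ is distinguished if and only if $\theta^{n+1,n+1}(\tau)$ is nonzero and distinguished. One may then take $V$ of trivial discriminant.
\item If $\theta^{n,n}(\tau)\neq0$, then $\tau$ is distinguished if and only if $\theta^{n,n}(\tau)$ is distinguished.
\end{enumerate}
\end{thm}

Lu proved (i), with $V$ split, when $\theta^{n,n}(\tau)=0$. He proved (ii) when $\theta^{n,n}(\tau)$ has zero lift to $\Sp_{2n-2}(E)$. His theorem extended work of Zhang \cite{Zh} on regular supercuspidal representations.

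Lu's conjecture, in the form he gives in terms of parameters, concerns a supercuspidal $\tau$ whose parameter has one-dimensional summands, all nontrivial on $F^\times$. It asserts that $\tau$ is not distinguished.

\begin{coro}\label{conj}
This conjecture is true for odd $p$. It is false for $\Sp_4$ over every quadratic extension of $\mathbb{Q}_2$.
\end{coro}

In \S\ref{sec:ind} we collect what is needed from Mackey theory. In \S\ref{sec:endo} we show that the multiplicities of discrete series satisfy an endoscopic identity. In \S\ref{sec:disc} we combine this identity with positivity to settle the discrete series. Theorem \ref{main} is proved in \S\ref{sec:temp}, and its consequences in \S\ref{sec:theta}. The appendix lists the facts (A1)--(A5) on Langlands parameters that we quote.

\section{Invariant forms on induced representations}\label{sec:ind}
We write $H$ for $\Sp_{2n}(F)$, whatever $n$ is, and $\pi_H$ for coinvariants. We use $\times$ and $\rtimes$ for normalized induction, $r$ for normalized Jacquet functors, and $\nu=|\det|_E$. The exponent of an irreducible representation of $\GL_k(E)$ is the real number $e$ such that its central character has absolute value $|\cdot|_E^e$.

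Essentially square-integrable representations of $\GL_k(E)$ are identified with their parameters. For $\rho$ unitary supercuspidal, $\rho[u,v]$ denotes the one with cuspidal support $\rho\nu^u,\dots,\rho\nu^v$. It is a quotient of $\rho[u,w]\times\rho[w+1,v]$, and its Jacquet modules are the $\rho[w+1,v]\otimes\rho[u,w]$. We put $\rho S_{2x+1}=\rho[-x,x]$.

For a representation $\tau$ of $\GL_k(E)$, put $\ell(\tau)=\tau_{\GL_k(F)}$ and $u(\tau)=\bigoplus_h\tau_{U(h)}$, where $h$ runs over the classes of nondegenerate Hermitian forms of rank $k$.

\begin{thm}\label{GL}
Let $\tau$ be irreducible.
\begin{enumerate}[(i)]
\item \cite{Fl,AKT,Ma} We have $\dim\ell(\tau)\le1$, and $\ell(\tau)=0$ unless $\tau^\sigma\cong\tau^\vee$. If $\tau$ is tempered, then $\ell(\tau)\ne0$ if and only if its parameter is conjugate-orthogonal.
\item \cite{FLO,BP22} We have $u(\tau)=0$ unless $\tau^\sigma\cong\tau$. If $\tau\cong\tau^\sigma$ is essentially tempered, and $j$ of its essentially square-integrable factors are Galois invariant, then $\dim u(\tau)=2^j$.
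\end{enumerate}
\end{thm}

\subsection{The geometric lemma}
The $H$-orbit of an isotropic $E$-subspace $X$ of dimension $k$ is determined by
\[k_1=\dim X\cap X^\sigma,\qquad k_1+k_2=\dim X\cap X^{\sigma\perp},\]
and the Hermitian form $h=\xi\langle v,w^\sigma\rangle$ on $X/(X\cap X^{\sigma\perp})$, of rank $k_3=k-k_1-k_2$. Order the orbits lexicographically by $(k_1,k_2)$. Then $(\tau\rtimes\pi)|_H$ has a filtration with graded \emph{pieces} indexed by $(k_1,k_2,k_3)$. The $H$-homology of a piece is
\[\bigoplus_h \mathrm{H}_*\bigl(\GL_{k_1}(F)\times\GL_{k_2}(E)\times U(h)\times\Sp_{2n-2k-2k_2}(F),\ r_{k_1,k_2,k_3}(\tau)\otimes r_{k_2}(\pi)\bigr).\]
Here $g\in\GL_{k_2}(E)$ acts through $g$ on the first tensor factor and through $g^\sigma$ on the second. See \cite{Of,MO}: the modulus characters cancel for Galois pairs, and higher homology is covered by Shapiro's lemma and the exactness of Jacquet functors.

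The \emph{open} piece $(0,0,k)$ is a submodule, with coinvariants $u(\tau)\otimes\pi_H$. The \emph{closed} piece $(k,0,0)$ is a quotient, with coinvariants $\ell(\tau)\otimes\pi_H$. Let $\tau_1\otimes\tau_2\otimes\tau_3$ and $\tau'\otimes\pi'$ be constituents of the two Jacquet modules. We use two vanishing criteria.
\begin{itemize}
\item They have no homology unless $\tau_1$ has exponent $0$ and $\tau'$ has the cuspidal support of $\tau_2^{\sigma\vee}$. This follows from the action of the centre and of the Bernstein centre.
\item They have no coinvariants unless $\ell(\tau_1)\neq0$, $u(\tau_3)\ne0$ and $\tau'\cong\tau_2^{\sigma\vee}$.
\end{itemize}
We also twist by formal characters $\nu^{s}=\exp(s\log\nu)$ with values in $\C[[s]]$. The first criterion can then be checked at $s=0$.

\begin{lem}\label{semi}
If $\tau$ and $\pi$ have finite length, then $m(\tau\rtimes\pi)\ge\dim u(\tau)\cdot m(\pi)$.
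\end{lem}
\begin{proof}
The $\C[[s]]$-module $(\tau\nu^s\rtimes\pi)_H$ is finitely generated, because multiplicities for symmetric pairs are finite \cite{De}. The homology of each non-open piece is torsion, by the action of the centre. So the module has rank $\dim u(\tau)\cdot m(\pi)$. Now reduce modulo $s$.
\end{proof}

\subsection{Adding two summands}
Let $\rho$ be self-dual, and let $a=2x+1<b=2y+1$ be such that $\rho S_a$ and $\rho S_b$ are orthogonal. Put
\begin{equation}\label{DT}
\delta=\rho[-x,x],\qquad T=\rho[-y,-x-1],\qquad D=\rho[-y,x].
\end{equation}
Thus $D$ is a quotient of $T\times\delta$. An index $c$ in $\rho S_c$ will always have the parity of $a$.

\begin{lem}\label{two}
Assume $\rho^\sigma\cong\rho$. Let $\pi$ be tempered, with a parameter containing no $\rho S_c$ for $a<c\le b$. Then $(T\rtimes\pi)_H=u(T)\otimes\pi_H$. If the parameter does not contain $\rho S_a$ either, then only two pieces of $D\rtimes\pi$ can have homology, and there is an exact sequence
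\[u(D)\otimes\pi_H\to(D\rtimes\pi)_H\to\ell(\delta)\otimes u(T)\otimes\pi_H\to0.\]
In particular $m(D\rtimes\pi)\le4m(\pi)$.
\end{lem}
\begin{proof}
Since $\tau_1$ has exponent $0$, it is absent or, in the case of $D$, equal to $\delta$. It remains to exclude $k_2>0$. In that case $\tau'$ has cuspidal support $[x+1,t]$, or (for $D$ only) $[-x,t]$, with $t\le y$. By the Langlands classification, a Jacquet module of $\tau'$ has a constituent beginning with $\rho[x+1,z]$, respectively $\rho[-x,z]$, for some $z\le t$. By (A2), the parameter of $\pi$ then contains $\rho S_{2z+1}$ with $z>x$, respectively $z\ge x$. This is a contradiction.
\end{proof}

\section{An endoscopic identity}\label{sec:endo}
In this section and the next, a \emph{discrete parameter} is a multiplicity-free sum of irreducible orthogonal representations of $WD_E$, of any dimension and determinant. We call it odd or even according to its dimension. For odd $\phi$ we write $\pi(\phi,\eta)$ for $\pi(\phi\otimes\det\phi,\eta)$. Characters of representations are multiplied by the square root of the Weyl discriminant over $E$.

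\subsection{Stable multiplicities}
Let $\mathcal{P}_n$ be the set of separable monic $P\in F[Z]$ of degree $2n$ with $P(\pm1)\ne0$, all of whose irreducible factors are reciprocal. Let $j(P)$ be the number of these factors. Write $K=F[Z]/(P)=\prod K_i$. Let $K_i^+$ be the fixed field of $Z\mapsto Z^{-1}$, and let $y_i\in K_i$ be the image of $Z$. The characteristic polynomial maps the compact torus $\prod\ker N_{K_i/K_i^+}$ to $\mathcal{P}_n$, locally homeomorphically near $(y_i)$. Let $dP$ be the measure that corresponds locally to the Haar probability measure.

The elliptic conjugacy classes of $H$ with characteristic polynomial $P$ are indexed by anti-invariant elements $c_i\in K_i^\times$ modulo norms \cite{Wa}. There are $2^{j(P)}$ of them. For a discrete series $\pi$ with character $\Phi_\pi$, the formula of \cite{BP18} reads
\begin{equation}\label{BP}
m(\pi)=\int_{\mathcal{P}_n}\sum_{\gamma\mapsto P}\Phi_\pi(\gamma)\,dP.
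\end{equation}

Let $Q\in E[Z]$ be a reciprocal polynomial. For odd $\phi$, let $\Phi_\phi(Q)$ be the value of the stable character of its packet at an element with characteristic polynomial $Q$. For even $\phi$, use the quasi-split special orthogonal group with discriminant character $\det\phi$, and add the values of the stable character at the two stable classes with polynomial $Q$. If there are no such classes, put $\Phi_\phi(Q)=0$. Define
\[f(\phi)=\int_{\mathcal{P}_n}2^{j(P)}\Phi_\phi(P)\,dP\quad(\dim\phi=2n),\qquad f(\phi)=2\int_{\mathcal{P}_n}2^{j(P)}\Phi_\phi(P)\,dP\quad(\dim\phi=2n+1).\]
We set $f(0)=1$, and we replace $f(\phi)$ by $0$ if $\det\phi|_{F^\times}\neq1$. For even $\phi$ this replacement changes nothing.

Let $\phi\ne0$ and $\det\phi|_{F^\times}=1$. If $\phi$ is odd, \eqref{BP} gives $f(\phi)=2\sum_\eta m(\pi(\phi,\eta))$. If $\phi$ is even, the special orthogonal group has two quasi-split $F$-forms, with different discriminants. A polynomial $P$ of the right discriminant comes from $2^{j(P)-1}$ classes of the corresponding full orthogonal group, and each splits into two classes of the special one. So by \cite{BP18}, $f(\phi)$ is twice the sum of the multiplicities of the packet for these two forms. In both cases $f(\phi)$ is a nonnegative even integer.

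The function $f$ is unchanged under twisting by a quadratic character $\chi$ trivial on $F^\times$. For odd $\phi$ this is clear. For even $\phi$ the twist multiplies $\Phi_\phi$ by $\chi$ of the spinor norm, which is trivial on $F$-points.

\begin{thm}[Beuzart-Plessis--Wan {\cite[\S9.2]{BW}}]\label{BW}
We have $f(\phi)=0$ unless $\phi$ is conjugate-orthogonal. If $\phi$ is a sum of $l$ irreducible conjugate-orthogonal representations, then $f(\phi)=2^l$.
\end{thm}

\subsection{The identity}
For $s\in A_\phi$, let $\phi_s$ be the sum of those $\delta$ for which $e_\delta$ occurs in $s$.

\begin{prop}\label{endo}
Let $\phi$ be an odd discrete parameter with $\det\phi|_{F^\times}=1$. For all $s\in A_\phi$,
\[g_\phi(s):=2\sum_\eta\eta(s)\,m(\pi(\phi,\eta))=f(\phi_s)\,f(\phi-\phi_s).\]
\end{prop}
\begin{proof}
After twisting, and after replacing $s$ by $s+z_\phi$ if necessary, we may assume that $\det\phi=1$ and that $\phi^-=\phi_s$ is even. Put $\phi^+=\phi-\phi^-$. For $\gamma\in H$ with invariants $(P,c_i)$, the character relation of \cite[Theorem 2.2.1]{Ar13} over $E$ is
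\[\sum_\eta\eta(s)\Phi_{\pi(\phi,\eta)}(\gamma)=\sum_{Q^+Q^-=P}\Delta(\gamma,Q^-)\,\Phi_{\phi^+}(Q^+)\,\Phi_{\phi^-}(Q^-).\]
The sum is over factorizations into reciprocal polynomials over $E$ of the appropriate degrees. By \cite[\S1.10]{Wa} and \cite[\S5.3]{KS}, the Whittaker normalized transfer factor is
\[\Delta(\gamma,Q^-)=\epsilon(\tfrac12,\det\phi^-,\psi_0)^{\pm1}\prod_{i,L}\mathrm{sgn}_{K_i\otimes_{K_i^+} L/L}(C_i),\qquad C_i=\kappa\, c_iP'(y_i)P(-1)y_i^{1-n}\in K_i^+.\]
Here $L$ runs over the field factors of $K_i^+\otimes_FE$ that belong to $Q^-$. The constant $\kappa$ depends only on the pinning, and it lies in $F^\times$.

Suppose that $Q^-\notin F[Z]$. Then for some $i$ we have $K_i^+\otimes E=K_i^+\times K_i^+$, with exactly one factor belonging to $Q^-$. Changing the class of $c_i$ changes the sign of $\Delta$. So this factorization contributes $0$ to the sum over $\gamma\mapsto P$.

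Suppose that $Q^-\in F[Z]$ and $\Phi_{\phi^-}(Q^-)\neq0$. For each $i$ belonging to $Q^-$, the product over $L$ equals
\[\mathrm{sgn}_{K_i/K_i^+}\bigl(N_{K_i^+\otimes E/K_i^+}C_i\bigr)=\mathrm{sgn}_{K_i/K_i^+}(C_i^2)=1.\]
Also $\det\phi^-$ is trivial on $F^\times$, so its root number for $\psi_0$ is $1$ by the theorem of Fr\"ohlich--Queyrut \cite[\S5]{GGP}. Hence $\Delta=1$.

By \eqref{BP}, therefore,
\[\sum_\eta\eta(s)m(\pi(\phi,\eta))=\int_{\mathcal{P}_n}2^{j(P)}\sum_{P^+P^-=P}\Phi_{\phi^+}(P^+)\Phi_{\phi^-}(P^-)\,dP,\]
where now $P^\pm\in F[Z]$. The function $j$ is additive, and multiplication of coprime polynomials preserves the measures locally. So the integral is $\frac12f(\phi^+)f(\phi^-)$.
\end{proof}

Since multiplicities are nonnegative, we obtain
\begin{equation}\label{pos}
g_\phi(s)\le g_\phi(0)=f(\phi).
\end{equation}
If equality holds, then $\eta(s)=1$ for all distinguished $\pi(\phi,\eta)$, and $g_\phi$ is invariant under translation by $s$.

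\section{The discrete series}\label{sec:disc}
A conjugate-orthogonal discrete parameter is a sum of irreducible conjugate-orthogonal representations and of \emph{pairs} $\alpha=\delta\oplus\delta^\sigma$ with $\delta^\sigma\not\cong\delta$. We put $e_\alpha=e_\delta+e_{\delta^\sigma}$. The first lemma uses the see-saw argument of \cite[\S4]{Lu}.

\begin{lem}\label{one}
If a pair $\alpha$ satisfies $f(\alpha)=0$, then $f(\mathbf1+\alpha)=0$.
\end{lem}
\begin{proof}
By Theorem \ref{BW} and Proposition \ref{endo}, $g_{\mathbf 1+\alpha}$ is supported on $\{0,z_{\mathbf1+\alpha}\}$. So $m$ is constant on the packet, and it suffices to find one member that is not distinguished.

Let $\dim\alpha=2n$. There are two $2n$-dimensional quadratic spaces over $E$ with discriminant character $\det\alpha$. One of them, $V^+$, comes from $F$; call the other $V^-$. By (A5), some member $\pi$ of the packet is a theta lift from $\Oo(V^-)$.

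View $V^\pm$ as $F$-spaces with the forms $tr_{E/F}(\xi\,\cdot)$. Then $V^+$ becomes split. Since corestriction is injective on the Brauer group of $E$, the space $V^-$ becomes the non-split space of dimension $4n$ and trivial discriminant. By the conservation relation \cite{SZ}, the trivial representation of $H$ first occurs in the non-split tower in dimension $4n+4$. So the Weil representation has no $H$-invariant form, and neither has its quotient $\pi$.
\end{proof}

\begin{prop}\label{pair}
Let $\alpha=\rho S_a+\rho^\sigma S_a$ be a pair. Let $\phi_0$ be an odd conjugate-orthogonal discrete parameter containing no $\rho S_c$ with $c\ge a$. Then $f(\alpha)=2$ and $f(\phi_0+\alpha)=2f(\phi_0)$.
\end{prop}
\begin{proof}
We may twist so that $\det\phi_0=1$. Put $b=a+2$, $\beta=\rho S_b+\rho^\sigma S_b$ and $g=g_{\phi_0+\alpha+\beta}$. Let $D$ be as in \eqref{DT}, and let $\pi_0=\pi(\phi_0,\eta_0)$. By (A4) there are exact sequences
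\[0\to L\to D^\sigma\rtimes\pi_0\to\pi^+\oplus\pi^-\to0,\qquad 0\to L^{\epsilon}\to D\rtimes\pi^\epsilon\to\pi^{+,\epsilon}\oplus\pi^{-,\epsilon}\to0.\]
The $\pi^{\epsilon',\epsilon}$ are discrete series with parameter $\phi_0+\alpha+\beta$.

Since $\rho^\sigma\not\cong\rho$, only the piece with $k_1=k_3=0$ of any $D\rtimes\Sigma$ or $D^\vee\rtimes\Sigma$ can have coinvariants. By (A4) and (A2), it follows that
\begin{equation}\label{mackey}
m(D\rtimes\pi^\epsilon)\le m(\pi_0),\qquad m(D\rtimes L)=0,\qquad m(L^\epsilon)\le m(D^\vee\rtimes\pi^\epsilon)=0.
\end{equation}
Let $N(\epsilon',\epsilon)$ be the sum of $m(\pi^{\epsilon',\epsilon})$ over all $\eta_0$. Apply Fourier inversion on the group of order $16$ generated by the four new summands. By Theorem \ref{BW}, only four terms survive:
\[32N(\epsilon',\epsilon)=g(0)+g(e_\alpha+e_\beta)+\epsilon\epsilon'\bigl(g(e_\alpha)+g(e_\beta)\bigr).\]
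By \eqref{mackey}, $N(+,\epsilon)+N(-,\epsilon)\le\frac12f(\phi_0)$. Hence
\begin{equation}\label{upper}
f(\alpha)f(\phi_0+\beta)+f(\beta)f(\phi_0+\alpha)=16\bigl(N(+,\epsilon)-N(-,\epsilon)\bigr)\epsilon\le8f(\phi_0).
\end{equation}

We claim that $f(\alpha)\neq0$. Suppose not, and take $\phi_0=\mathbf1$. By Lemma \ref{one}, the left side of \eqref{upper} vanishes. The integers $N(\pm,\epsilon)$ are then equal and have sum at most $1$, so they are zero. With \eqref{mackey}, this gives $m(D\times D^\sigma\rtimes\pi_0)=0$. But $u(D\times D^\sigma)\ne0$, which contradicts Lemma \ref{semi}.

Thus $f(\alpha)\ge2$ for every pair, and in particular $f(\beta)\geq2$. By \eqref{pos}, we have $f(\phi_0+\alpha)\ge f(\alpha)f(\phi_0)$, and likewise for $\beta$. So the left side of \eqref{upper} is at least $8f(\phi_0)$, and all these inequalities are equalities. This gives $f(\phi_0+\alpha)=2f(\phi_0)$, and the case $\phi_0=\mathbf1$ gives $f(\alpha)=2$.
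\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for discrete $\phi$]
By Theorem \ref{BW}, we may assume that $\phi$ is the sum of $l$ conjugate-orthogonal summands and $l'$ pairs. Let $B\subset A_\phi$ be spanned by the corresponding $e_\delta$ and $e_\alpha$. Then $g_\phi$ vanishes outside $B$.

By Proposition \ref{pair} and induction, $f(\phi)=2^{l+l'}$, and the same formula holds for every odd conjugate-orthogonal discrete parameter. So $g_\phi(e_\alpha)=g_\phi(0)$ for each pair $\alpha$, and $g_\phi$ is invariant under $e_\alpha$. Given $s\in B$, we may therefore move all the pairs into whichever of $\phi_s$ and $\phi-\phi_s$ is odd. Theorem \ref{BW} applies to the other one, and we get $g_\phi(s)=2^{l+l'}$. Finally,
\[m(\pi(\phi,\eta))=\frac1{2|A_\phi|}\sum_{s\in B}\eta(s)g_\phi(s).\]
Since $|A_\phi|=2^{l+2l'}$ and $|B|=2^{l+l'}$, this is $2^{l-1}$ if $\eta|_B=1$, and $0$ otherwise.
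\end{proof}

\section{Tempered representations and standard modules}\label{sec:temp}
Throughout this section $\pi_0=\pi(\phi_0,\eta_0)$ is tempered, $\cV=(\pi_0)_H$ and $m_0=\dim\cV$.

\subsection{Families}
Let $\delta_1,\dots,\delta_k$ be self-dual discrete series such that $\phi_0$ contains each $\delta_i^\sigma$ at most once. Put
\[\cO=\C[[s_1,\dots,s_k]],\qquad \mathcal{I}=\delta_1\nu^{s_1}\times\dots\times\delta_k\nu^{s_k}\rtimes\pi_0,\qquad\cN=\mathcal{I}_H.\]
The minimal number of generators of $\cN$ is $m(\delta_1\times\dots\times\delta_k\rtimes\pi_0)$.

A \emph{pattern} $w$ declares each index $i$ to be open, or closed, or paired with an index $j\neq i$ such that $\delta_j\cong\delta_i^\sigma$. Each pair carries a sign. Let $\fp_w$ be the ideal generated by the $s_i$ for closed $i$ and by the $s_i\pm s_j$ for the pairs. Distinct patterns give distinct ideals.

\begin{lem}\label{filt}
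The module $\cN$ has a filtration indexed by the patterns. The graded piece of $w$ is free over $\cO/\fp_w$, of rank
\[m_0\prod_{i\ \mathrm{open}}\dim u(\delta_i)\prod_{i\ \mathrm{closed}}\dim\ell(\delta_i).\]
The patterns in which $1$ is open come first, and they form the submodule $u(\delta_1)\otimes\cN'[[s_1]]$, where $\cN'$ is the module attached to $\delta_2,\dots,\delta_k$.
\end{lem}
\begin{proof}
Write $\mathcal{I}=\delta_1\nu^{s_1}\rtimes\mathcal{I}'$ and use induction on $k$. Modulo the maximal ideal, $\mathcal{I}'$ is tempered, so every $\tau'$ has exponent $\ge0$. A proper initial factor of a Jacquet module of $\delta_1$ has positive exponent. So only the open piece, the closed piece and the piece $k_1=k_3=0$ can have homology.

In the last of these pieces $\tau'$ has exponent $0$. It is therefore tempered, and it equals $\delta_1^\sigma$ because it has the same cuspidal support. By the Bernstein--Zelevinsky lemma and (A2), the relevant part of $r(\mathcal{I}')$ is filtered by the modules $\delta_j\nu^{\mp s_j}\otimes\mathcal{I}'_j$ with $\delta_j\cong\delta_1^\sigma$. Here $\mathcal{I}_j'$ is $\mathcal{I}'$ with the $j$-th factor omitted.

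Taking coinvariants and using the induction hypothesis, we obtain the stated graded pieces, provided that the connecting maps from $\mathrm{H}_1$ vanish. The homology of the term $(j,\pm)$ is killed by $s_1\pm s_j$. That of the closed piece, which comes last, is killed by $s_1$. In each case this linear form lies in no $\fp_w$ of an earlier term, so it is a nonzerodivisor on the part already constructed. Hence the connecting maps are zero.
\end{proof}

Let $W$ be a finite reflection group acting on the variables. We say that an $\cO$-module \emph{descends} if it has the form $\mathcal{M}\otimes_{\cO^W}\cO$.

\begin{lem}\label{desc}
Let $\delta_1=\dots=\delta_k=\delta$ be self-dual, and let $\pi_0$ be any irreducible tempered representation. Let $W=W(B_k)$ if $\delta\rtimes\pi_0$ is irreducible, and $W=W(D_k)$ otherwise. Then $\mathcal{I}_H$ descends.
\end{lem}
\begin{proof}
The normalized intertwining operators attached to $W(B_k)$ are holomorphic and invertible at $0$, and they are multiplicative up to constants \cite{Ar89}. At $0$ they are scalar for the transpositions, because $\delta\times\delta$ is irreducible. Hence they are scalar for all conjugates of transpositions. If $\delta\rtimes\pi_0$ is irreducible, they are also scalar for the sign changes.

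Rescale the operators for $w\in W$ to be the identity at $0$. We get a semilinear action of $W$ on $\mathcal{I}$, which commutes with the group and is trivial modulo the maximal ideal. For each compact open subgroup $J$, averaging a basis of $\mathcal{I}^J$ over $W$ gives an invariant basis. So $\mathcal{I}=\mathcal{I}^W\otimes_{\cO^W}\cO$.
\end{proof}

\begin{lem}\label{alg}
Let $\cN$ be a finitely generated $\cO$-module that descends. Suppose that it has a finite filtration whose first term $\cN^0$ is free of rank $q$. Suppose that the other graded pieces are torsion-free modules over $\cO/\fp$, for distinct nonzero ideals $\fp$ generated by linear forms. Let $\cT$ be the torsion submodule of $\cN$.
\begin{enumerate}[(i)]
\item Every associated prime of $\cT$ is one of the $\fp$, and it contains no root of $W$.
\item If $\cN_\fp=\cN^0_\fp\oplus\cT_\fp$ for each $\fp$ of height one containing no root, then $\cN/\cT$ is free of rank $q$.
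\end{enumerate}
In particular, $\cN$ is free of rank $q$ if every $\fp$ contains a root.
\end{lem}
\begin{proof}
(i) The first assertion is clear. Suppose that $\fp$ contains a root $\alpha$, and let $Y$ be the $\fp$-power torsion in $\cN_\fp$. The other graded pieces have no such torsion after localization. So $Y$ embeds in the piece attached to $\fp$, and $\alpha Y=0$.

Let $\cO_\alpha$ be the ring of invariants of the reflection in $\alpha$, so that $\cO=\cO_\alpha\oplus\alpha\cO_\alpha$. The module $\cN$ descends to $\cO_\alpha$, and $\fp$ is the only prime above $\fp\cap\cO_\alpha$. By flatness, $Y=Y_0\otimes_{\cO_\alpha}\cO$ for some $Y_0$. Now $\alpha Y=0$ forces $Y_0=0$.

(ii) The module $\cN/\cT$ descends, say to $\mathcal{M}$. Let $\Pi$ be the product of the positive roots. The inclusion $\Pi\cdot(\cN/\cT)\subset\cN^0$ holds at every prime of height one. Hence it holds, since $\cN^0$ is free. Consider the $\cO^W$-linear map
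\[\partial:\cO\to\cO^W,\qquad\partial(h)=|W|^{-1}\Pi^{-1}\sum_w\mathrm{sgn}(w)\,wh.\]
It satisfies $\partial(\Pi)=1$. So the composite $\mathcal{M}\xrightarrow{\Pi}\cN^0\subset\mathcal{M}\otimes\cO\xrightarrow{1\otimes\partial}\mathcal{M}$ is the identity. Thus $\mathcal{M}$ is a direct summand of a free $\cO^W$-module, and so it is free.
\end{proof}

\subsection{Summands of multiplicity two}
Let $\mathrm{ev}(\phi)$ be the number of orthogonal summands of $\phi$ with positive even multiplicity. Let $\delta=\rho S_a$ be orthogonal and not contained in $\phi_0$. By (A1), $\delta\rtimes\pi_0=\pi^+\oplus\pi^-$, where the sign is the value of $\eta$ on $e_\delta$. If $\delta^\sigma\not\cong\delta$ and $\delta^\sigma\not\subset\phi_0$, we write in the same way $\delta\times\delta^\sigma\rtimes\pi_0=\bigoplus\pi^{\epsilon,\epsilon'}$.

\begin{prop}\label{rank1}
Assume that Theorem \ref{main} holds for all tempered $\phi$ with $\mathrm{ev}(\phi)\le \mathrm{ev}(\phi_0)$. Assume also that $m_0\ne0$, and that $\phi_0$ contains each $\rho S_c$ with $c>a$ at most once.
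\begin{enumerate}[(i)]
\item If $\delta^\sigma\not\cong\delta$, then $m(\pi^{\epsilon,\epsilon})\ge m_0$ for both signs $\epsilon$.
\item If $\delta$ is conjugate-symplectic, then $m(\pi^\pm)\ge m_0$.
\item If $\delta$ is conjugate-orthogonal, then $m(\pi^+)=3m_0$ and $m(\pi^-)=0$.
\end{enumerate}
\end{prop}
\begin{proof}[Proof of (i) and (ii)]
(i) Let $\pi$ be tempered, with a parameter containing $\rho S_c$ and $\rho^\sigma S_c$ but neither $\rho S_{c+2}$ nor $\rho^\sigma S_{c+2}$. Apply (A3) to $\rho^\sigma S_c$ to get $\pi'$, and then to $\rho S_c$ to get $\pi''$. Then $\pi''$ is a quotient of $\rho\nu^{-(c+1)/2}\rtimes\pi'$. Only the piece $k_1=k_3=0$ can have coinvariants, so (A3) gives $m(\pi'')\le m(\pi)$.

Start from $\pi^{\epsilon,\epsilon}$. Raise in this way all the summands with $c>a$, beginning with the largest, and then raise one copy of $\delta$ and of $\delta^\sigma$. The resulting parameter has the same $\mathrm{ev}$ as $\phi_0$. By Theorem \ref{main}, the resulting representation has multiplicity $m_0$.

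(ii) All the $\rho S_c$ are conjugate-symplectic. Since $m_0\neq0$, none with $c>a$ occurs in $\phi_0$. Take $b=a+2$ in \eqref{DT}, and consider the sequence of (A4):
\[0\to L\to D\rtimes\pi_0\to\pi_1^+\oplus\pi_1^-\to0.\]
By Theorem \ref{main}, $m(\pi_1^\pm)=0$. So invariant forms on $D\rtimes\pi_0$ restrict injectively to $L$. By Lemma \ref{semi}, they form a space of dimension at least $2m_0$. The image of $T\rtimes\pi^\pm$ in $D\rtimes\pi_0$ is nonzero by (A4), so it contains $L$. By Lemma \ref{two}, $2m(\pi^\pm)=m(T\rtimes\pi^\pm)\ge2m_0$.
\end{proof}

\begin{proof}[Proof of (iii)]
By Lemma \ref{filt}, the module $\cN_s=(\delta\nu^s\rtimes\pi_0)_H$ sits in an exact sequence
\begin{equation}\label{Ns}
0\to u(\delta)\otimes\cV[[s]]\to\cN_s\to\cV\to0.
\end{equation}
So $m(\pi^+)+m(\pi^-)\le3m_0$, with equality exactly when \eqref{Ns} splits.

Let $C$ be the set of $c>a$ with $\rho S_c\subset\phi_0$. Since $m_0\ne0$, the character $\eta_0$ is $+1$ on these summands. We may replace $C$ by any finite set whose cardinality has the same parity, keeping the signs $+1$. This gives distinguished representations $\pi_0(C)$, with parameters of the same $\mathrm{ev}$. Let $(*_C)$ be assertion (iii) for $\pi_0(C)$.

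Call $C'=C\cup\{b,b'\}$ an \emph{enlargement} of $C$ if $a<b<b'$ and $C\cap[b,b']=\emptyset$. Any two sets of the same parity are connected by enlargements and their inverses. So the following three steps prove (iii). In each step $\pi_0$ denotes $\pi_0(C)$.

\emph{Step 1: $(*_C)$ holds if all elements of $C$ exceed $3a$.} Take $b=3a$ in \eqref{DT}, so that $T=\delta\nu^{-a}$. Put $I=D\rtimes\pi_0$. Its quotient $\pi_1^+$ in (A4) has multiplicity $4m_0$ by Theorem \ref{main}. By Lemma \ref{two}, it follows that $I_H=(\pi_1^+)_H$ and that
\[0\to u(D)\otimes\cV\to I_H\to u(T)\otimes\cV\to0\]
is exact. Put $\Sigma=\delta\rtimes\pi_0$. The map $T\rtimes\Sigma\to I$ gives a surjection $q:u(T)\otimes\Sigma_H\to I_H$.

Let $j:u(\delta)\otimes\cV\to\Sigma_H$ come from the open piece. Then $q\circ(1\otimes j)=\mu\otimes1_\cV$, where $\mu$ is the composite
\[\mu:u(T)\otimes u(\delta)\to u(T\times\delta)\to u(D),\]
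and the first arrow comes from the open orbits of the unitary groups. The other orbits match a factor of a Jacquet module of $T$ with one of $\delta$ \cite[\S6]{FLO}. They contribute nothing, since the cuspidal supports are disjoint. So $\mu$ is onto.

We claim that $\mu(u(T)\otimes v)\ne0$ for all nonzero $v\in u(\delta)$. Consider the automorphism $g\mapsto{}^tg^{-1}$ followed by the twist by $\nu^{-a}$. It carries $T\times\delta$ to itself, and hence its unique irreducible quotient $D$ to itself. It permutes the unitary groups and exchanges the two tensor factors. So if the claim failed, we would also have $\mu(v'\otimes u(\delta))=0$ for some $v'\neq0$. Since $u(T)$ and $u(\delta)$ have dimension $2$, the map $\mu$ would have rank at most $1$. This contradicts $\dim u(D)=2$.

The claim shows that $j$ is injective, so $m(\Sigma)=3m_0$. Next, $q$ induces a surjection
\[u(T)\otimes(\Sigma_H/\mathrm{im}\,j)\to I_H/(u(D)\otimes\cV)\]
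between spaces of dimension $2m_0$, which is therefore bijective. Together with the claim, this shows that $q(u(T)\otimes v)\neq0$ for every nonzero $v\in\Sigma_H$. But $q$ kills $u(T)\otimes(\pi^-)_H$, because $\pi_1^+$ is not a quotient of $T\rtimes\pi^-$. Hence $m(\pi^-)=0$.

\emph{Step 2: $(*_{C'})$ implies $(*_C)$, for an enlargement $C'$ of $C$.} From now on, let $D$ be the representation attached by \eqref{DT} to $(b,b')$, and put $\pi_1=\pi_0(C')$. By Theorem \ref{main}, $m(\pi_1)=4m_0$. Write $\delta\rtimes\pi_1=\Sigma^+\oplus\Sigma^-$. By (A4), $\Sigma^\pm$ is a quotient of $D\rtimes\pi^\pm$. So Lemma \ref{two} gives
\begin{equation}\label{down}
m(\Sigma^\pm)\le4m(\pi^\pm).
\end{equation}
Thus $m(\Sigma^+)=12m_0$ implies $m(\pi^+)\ge3m_0$, and this gives $(*_C)$.

\emph{Step 3: $(*_C)$ implies $(*_{C'})$.} By \eqref{down}, $m(\Sigma^-)=0$. It remains to show that $m(\delta\rtimes\pi_1)\ge12m_0$.

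Put $I=D\rtimes\pi_0$, so that $I_H=(\pi_1)_H$. Any nontrivial contribution of $D$ to the general linear part of a Jacquet module of $I$ involves $\rho\nu^{(b-1)/2}$ or $\rho\nu^{(b'-1)/2}$. Neither lies in the support of $\delta$. So the sequence \eqref{Ns} also holds with $I$ in place of $\pi_0$. Comparing it with the sequence for $\pi_1$, we get $m(\delta\rtimes\pi_1)=m(\delta\rtimes I)$.

The representations $\delta$ and $D$ are not linked. So $\delta\nu^s\times D\nu^t\cong D\nu^t\times\delta\nu^s$ over $\C[[s,t]]$, by the standard intertwining operator times a suitable power of $s-t$. View the vectors of $(\delta\times D)\rtimes\pi_0$ as sections over a variety of isotropic subspaces $X$. Their supports do not depend on the order of the two factors. Put $k(X)=\dim X\cap X^\sigma$, and let $d<d'$ be the dimensions of $\delta$ and $\rho S_b$. We exhibit three families of invariant forms.
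\begin{enumerate}[(a)]
\item Lemma \ref{two}, applied to $D\rtimes(\delta\rtimes\pi_0)$, gives $6m_0$ independent forms supported on $k(X)\ge d'$.
\item Through the closed piece of $\delta\rtimes I$, each invariant form $\lambda$ on $I$ gives a form supported on $k(X)\ge d$. Its support meets $k(X)=d$ if $\lambda$ is nonzero on the open piece of $I$. Since $m(I)=4m_0$, this gives $2m_0$ forms that are independent modulo those in (a).
\item There are $4m_0$ forms that are independent on the iterated open piece, where $k(X)=0$.
\end{enumerate}
Together they give the required bound, so it remains to justify (c).

Let $\cN=(D\nu^t\times\delta\nu^s\rtimes\pi_0)_H$. By Lemma \ref{two}, and the argument on connecting maps in Lemma \ref{filt}, there is an exact sequence
\[0\to\cN_s[[t]]^{\oplus2}\to\cN\to\cN_s^{\oplus2}\to0.\]
The iterated open piece gives a free submodule $\cN^0$ of rank $4m_0$. The quotient $\cN/\cN^0$ is supported on $st=0$. It has length $2m_0$ at the prime $(s)$ and length $4m_0$ at the prime $(t)$.

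Since \eqref{Ns} splits, the torsion of $\cN$ has length $2m_0$ at $(s)$. At $(t)$ we reverse the two factors. The non-open pieces for $\delta\nu^s$ then disappear on localization, so $\cN$ agrees at $(t)$ with $(D\nu^t\rtimes\pi_0)_H[[s]]^{\oplus2}$. The module $(D\nu^t\rtimes\pi_0)_H$ has rank $2m_0$ and needs $4m_0$ generators. Hence the torsion of $\cN$ has length at least $4m_0$ at $(t)$.

So the injection $\cN^0\to\cN/\mathrm{torsion}$ is an isomorphism at all primes of height one. As $\cN^0$ is free, it is an isomorphism. Thus $\cN^0$ is a direct summand of $\cN$, which gives (c).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
First let $\pi=\pi(\phi,\eta)$ be tempered. We use induction on $(\mathrm{ev}(\phi),n)$, ordered lexicographically. The discrete case was settled in \S\ref{sec:disc}. In each case below we compare $\pi$ with a representation $\pi_0$ to which the induction hypothesis applies, and the relation we find is the one asserted by the theorem.

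\emph{Case 1: some summand $\delta$ is not self-dual.} Remove from $\phi$ all copies of $\delta,\delta^\vee,\delta^\sigma,\delta^{\sigma\vee}$ to get $\phi_0$. Then $\pi=\tau\rtimes\pi_0$. Here $\tau$ is the product of all copies of $\delta$ and, if $\delta^{\sigma\vee}\not\cong\delta,\delta^\vee$, of all copies of $\delta^{\sigma\vee}$.

By temperedness, a piece has coinvariants only if all the $\tau_i$ have exponent $0$. They are then products of factors of $\tau$, and (A2) gives $k_2=0$. If $\delta^\sigma\cong\delta$, then $\ell(\tau_1)=0$ for $k_1>0$. So only the open piece contributes, and Lemma \ref{semi} gives $m(\pi)=2^{a_\delta}m_0$. Otherwise $u(\tau_3)=0$ for $k_3>0$. So only the closed piece contributes, and $m(\pi)=\dim\ell(\tau)\cdot m_0$. We conclude by Theorem \ref{GL}.

\medskip
Now suppose that all summands are self-dual. Choose a summand $\delta=\rho S_a$ with $a_\delta\ge2$. If possible, choose it symplectic or of odd multiplicity. Otherwise choose it with $a$ maximal; all odd multiplicities are then equal to $1$.

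Remove from $\phi$ as many copies of $2\delta$ and of $2\delta^\sigma$ as possible, and call the result $\phi_0$. Put $k=\lfloor a_\delta/2\rfloor$. Let $I$ be the representation induced from $\pi_0$ and the removed discrete series, and let $\cN$ be the module of its family. By Lemma \ref{filt}, we may assume $m_0\neq0$. When $\delta\rtimes\pi_0$ is reducible we have $\mathrm{ev}(\phi_0)<\mathrm{ev}(\phi)$, so Proposition \ref{rank1} applies.

\emph{Case 2: $\delta^\sigma\not\cong\delta$.} No index can be open or closed. So $\cN=0$ unless $\delta$ and $\delta^\sigma$ have the same multiplicity, which we now assume. There are then $2^kk!$ patterns. Set to zero the variables attached to $\delta^\sigma$. By Lemma \ref{filt}, the resulting module has dimension at most $2^kk!\,m_0$. By Lemma \ref{desc}, it descends in the remaining variables, so its dimension is at least $|W|\,m(I)$. Hence $m(I)\le m_0$ if $I$ is irreducible, and $m(I)\le2m_0$ otherwise.

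By Lemma \ref{semi}, induction with $\delta\times\delta^\sigma$ does not decrease $m$. So $m(\pi)=m_0$ if $I$ is irreducible. Otherwise, by Proposition \ref{rank1}(i), the two summands of $I$ with $\eta(e_\delta)=\eta(e_{\delta^\sigma})$ have multiplicity $m_0$, and the other two are not distinguished.

\emph{Case 3: $\delta^\sigma\cong\delta$ and $I$ is irreducible.} Here $W=W(B_k)$, and every nonzero $\fp_w$ contains a root. By Lemma \ref{alg}, $m(\pi)=2^km_0$.

\emph{Case 4: $\delta$ is conjugate-symplectic and $I$ is reducible.} Here $W=W(D_k)$ and no index is closed. So Lemma \ref{alg} again gives $m(I)=2^km_0$. The two summands of $I$ are $\delta^{\times(k-1)}\rtimes\pi^\pm$. By Proposition \ref{rank1}(ii) and Lemma \ref{semi}, each has multiplicity at least $2^{k-1}m_0$. So equality holds for both.

\emph{Case 5: $\delta$ is conjugate-orthogonal and $I$ is reducible.} Put $q=2^{k-1}m_0$. By Proposition \ref{rank1}(iii) and Lemma \ref{semi}, the summand $\delta^{\times(k-1)}\rtimes\pi^+$ has multiplicity at least $3q$. It is therefore enough to show that $\cN$ is generated by $3q$ elements.

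Here $W=W(D_k)$, and the nonzero $\fp_w$ containing no root are the $(s_i)$. At each of them, $\cN/\cN^0$ has length $q$. The first two steps of the filtration form the submodule
\[u(\delta)^{\otimes(k-1)}\otimes\cN_{s_k}[[s_1,\dots,s_{k-1}]],\]
and \eqref{Ns} splits. So the torsion submodule $\cT$ has length $q$ at $(s_k)$, and by symmetry at every $(s_i)$. By Lemma \ref{alg}, $\cN/\cT$ is free of rank $2q$, and the associated primes of $\cT$ are the $(s_i)$. It follows that $\cT$ is killed by $e=s_1\cdots s_k$.

Write $\cT=\cT_0\otimes_{\cO^W}\cO$. Then $\cT_0$ is a module over
\[\Lambda=\cO^W/(e)=\cO'^{\,W(B_{k-1})},\qquad\text{where }\cO'=\cO/(s_k).\]
The exact sequence
\[0\to\cO'\xrightarrow{s_1\cdots s_{k-1}}\cO/(e)\xrightarrow{s_k}\cO/(e)\to\cO'\to0\]
consists of free $\Lambda$-modules. So the kernel $\cN[s_k]$ of $s_k$ on $\cN$ is isomorphic to $\cT_0\otimes_\Lambda\cO'$. In particular, it descends for $W(B_{k-1})$.

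The filtration of $\cN$ induces one on $\cN[s_k]$, in which only the patterns with $k$ closed survive. Its first term is free of rank $q$ over $\cO'$. The other graded pieces are torsion-free over the rings $\cO/\fp_w$, and the image of each such $\fp_w$ in $\cO'$ contains a root of $B_{k-1}$. By Lemma \ref{alg}, $\cN[s_k]$ is free of rank $q$ over $\cO'$. Hence $\cT_0$ and $\cT$ are generated by $q$ elements, and $\cN$ by $3q$ elements. This completes the tempered case.

\medskip
Finally, write a non-tempered standard module as $\tau\nu^t\rtimes M'$. Here $\tau$ is tempered, $t>0$, and $M'$ is a standard module whose twists are smaller than $t$. The exponent of $\tau_1$ is at least $k_1t$, so $k_1=0$. Then the exponent of $\tau_2$ is at least $k_2t$. If $k_2>0$, the exponent of $\tau'$ exceeds $-k_2t$; so $k_2=0$ as well. Only the open piece has homology, and
\[m(\tau\nu^t\rtimes M')=\dim u(\tau)\cdot m(M').\]
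Theorem \ref{GL}(ii) and induction finish the proof.\qed

\begin{rem}
For a non-generic packet, Theorem \ref{main} gives only an upper bound for the multiplicity of the Langlands quotient. We do not determine that multiplicity. Prasad's formula concerns generic packets.
\end{rem}

\section{Distinction and the theta correspondence}\label{sec:theta}
The following lemma uses the see-saw diagrams of \cite[\S4]{Lu}.

\begin{lem}\label{up}
\begin{enumerate}[(i)]
\item Let $\tau$ be a distinguished tempered representation of $\Sp_{2n}(E)$. Then $\theta^{n+1,n+1}(\tau)$ is nonzero and $\Oo(V)$-distinguished for some $V$ of trivial discriminant.
\item Let $\Sigma$ be a distinguished tempered representation of $\Oo_{n,n}(E)$. Then its theta lift to $\Sp_{2n}(E)$ is nonzero and distinguished.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G$ be $\Sp_{2n}(E)$ or $\Oo_{n,n}(E)$. The form $tr_{E/F}(\xi\,\cdot)$ embeds $G$ in $\Sp_{4n}(F)$, respectively $\Oo_{2n,2n}(F)$. Let $I(s)$ be the Siegel degenerate principal series of the larger group.

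Stratify the Lagrangians $L$ by $i=\dim_E(L\cap\xi L)$. The open stratum $i=0$ is the set of $F$-forms of the $E$-space. For $i>0$, the corresponding subquotient of $I(s)|_G$ is parabolically induced from a representation on which $\GL_i(E)$ acts by $\nu^{s+i/2}$. Take $s=1/2$. By second adjointness and Casselman's criterion, these subquotients have no $\mathrm{Ext}$ in any degree against a tempered representation.

So $\tau$, respectively $\Sigma$, is a quotient of $I(1/2)|_G$ as soon as its contragredient is distinguished. This is the case, because $\Sigma^\vee\cong\Sigma$ and $\tau^\vee$ is conjugate to $\tau$ under $\mathrm{GSp}_{2n}(F)$.

Let $R(\cdot)$ denote the big theta lift of the trivial representation. We use \cite[Proposition 7.2]{GI}. In case (i), $I(1/2)=R(V^+)+R(V^-)$, where $V^\pm$ are the spaces of dimension $2n+2$ and trivial discriminant. Both split over $E$. In case (ii), $I(1/2)=R(\Sp_{2n})+R(\Sp_{2n})\otimes\det$, and $\det$ is trivial on $G$. The see-saw identities are
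\[\Hom_G(R(V^\pm),\tau)=\Hom_{\Oo(V^\pm)}(\Theta(\tau),\C),\qquad\Hom_G(R(\Sp_{2n}),\Sigma)=\Hom_{H}(\Theta(\Sigma),\C).\]
The big theta lifts here are zero or irreducible by (A5), and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theta}]
Let $\tau_1=\pi(\phi,\eta)$ be a tempered representation of $\Sp_{2r}(E)$ with $\theta^{r+1,r+1}(\tau_1)\ne0$. Let $\tau_2$ be the lift of $\theta^{r+1,r+1}(\tau_1)$ to $\Sp_{2r+2}(E)$. By (A5), $\tau_2=\pi(\phi+\mathbf1+\mathbf1,\eta_2)$, where $\eta_2$ extends $\eta$. Conditions (a) and (b) of Theorem \ref{main} for $\tau_2$ imply those for $\tau_1$. With Lemma \ref{up}, we obtain the cycle
\[\tau_1\text{ distinguished}\Rightarrow\theta^{r+1,r+1}(\tau_1)\text{ distinguished}\Rightarrow\tau_2\text{ distinguished}\Rightarrow\tau_1\text{ distinguished}.\]
Taking $\tau_1=\tau$ and using Lemma \ref{up}(i) proves (i).

For (ii), put $\Sigma=\theta^{n,n}(\tau)$. If $\Sigma$ has a nonzero lift $\tau_1$ to $\Sp_{2n-2}(E)$, then $\tau_1$ is tempered and $\tau_2=\tau$. So the cycle applies. If the lift is zero, the assertion is \cite[Theorem 1.2(ii)]{Lu}.
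\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
Let $p$ be odd, and let $\tau$ be supercuspidal and distinguished. Its parameter is conjugate-orthogonal of odd dimension. So it has an irreducible conjugate-orthogonal summand $\rho S_a$ of odd dimension. For odd $p$, an irreducible self-dual representation of $W_E$ of odd dimension is a character. Hence $\rho$ is a character, trivial on $F^\times$. Supercuspidal parameters have no gaps \cite{Xu}, so $\rho$ is itself a summand. This proves the conjecture; the argument needs only Theorem \ref{BW}.

Let $F=\mathbb{Q}_2$. It has a Galois extension with group $A_4$, which gives a representation $W_F\to\SO_3(\C)$. Since $A_4$ has no subgroup of index $2$, its restriction $\rho$ to $W_E$ is irreducible. The group $N_{E/F}E^\times/F^{\times2}$ has order $4$, so not all norms are squares in $E$. Hence there is a quadratic character $\chi$ of $E^\times$ with $\chi^\sigma\ne\chi$. Both $\chi$ and $\chi^\sigma$ are nontrivial on $F^\times$. The parameter
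\[\phi=\chi\oplus\chi^\sigma\oplus(\rho\otimes\chi\chi^\sigma)\]
is discrete, conjugate-orthogonal and of determinant $1$, and its packet consists of supercuspidal representations. By Theorem \ref{main}, $m(\pi(\phi,\mathbf 1))=1$.
\end{proof}

\begin{rem}
It is remarked in \cite[\S4]{Lu} that the conjecture holds for $n\le2$. The example shows that this requires a restriction on $p$.
\end{rem}

\appendix
\section{Tempered representations and Langlands parameters}
Let $\pi=\pi(\phi,\eta)$ be a tempered representation of $\Sp_{2n}(E)$. We quote the following facts.

\begin{enumerate}[({A}1)]
\item \cite{Ar13} If $\tau$ is a tempered representation of $\GL_k(E)$, then $\tau\rtimes\pi$ is the direct sum of the $\pi(\tau+\phi+\tau^\vee,\eta')$, over all $\eta'$ extending $\eta$.

\item \cite{Xu,At} If $\rho[u,v]\otimes\pi'$ occurs in a Jacquet module of $\pi$, then $u+v\ge0$ and $\rho S_{2v+1}\subset\phi$. If $u+v=0$, then $\rho S_{2v+1}\oplus\rho^\vee S_{2v+1}\subset\phi$.

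\item \cite{Xu,At} Suppose that $\rho S_c\subset\phi$ is orthogonal and $\rho S_{c+2}\not\subset\phi$. Let $\pi'$ be obtained by replacing one copy of $\rho S_c$ by $\rho S_{c+2}$, with the same sign. Put $z=(c+1)/2$. Then $\pi'$ is a quotient of $\rho\nu^{-z}\rtimes\pi$. The only constituent of $r(\pi')$ with first factor $\rho\nu^z$ is $\rho\nu^z\otimes\pi$, and it occurs once.

\item \cite{MT,Mu,Xu,At} Use the notation \eqref{DT}, and suppose that $\phi$ contains no $\rho S_c$ with $a\le c\le b$. There is an exact sequence
\[0\to L\to D\rtimes\pi\to\pi_1^+\oplus\pi_1^-\to0.\]
Here $L$ is the unique irreducible submodule, and it is a quotient of $D^\vee\rtimes\pi$. The representation $\pi_1^\pm$ has parameter $\phi+\rho S_a+\rho S_b$, and its character extends $\eta$ with value $\pm1$ on both new summands.

If $\delta\rtimes\pi=\pi^+\oplus\pi^-$, then $\pi_1^\epsilon$ is a quotient of $T\rtimes\pi^{\epsilon'}$ exactly when $\epsilon=\epsilon'$. For discrete $\pi$, the only constituent of $r(D\rtimes\pi)$ with first factor $D^\vee$ is $D^\vee\otimes\pi$. It occurs once in each $r(\pi_1^\pm)$ and does not occur in $r(L)$.

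The exact sequence is usually stated for discrete $\pi$. The tempered case follows by parabolic induction, since the unitary discrete series from which $\pi$ is induced are not linked with $D$.

\item \cite[Appendix C]{GI}, \cite{AG,CZ,Ha} Consider the theta lifts of tempered representations from $\Sp_{2n}(E)$ to $\Oo_{n+1,n+1}(E)$, and from $\Oo_{n,n}(E)$ to $\Sp_{2n}(E)$. When nonzero, the big theta lift is irreducible and tempered. Its parameter is obtained by adding $\mathbf1$, and its character extends the original one. Nonzero small theta lifts of tempered representations in the opposite directions are tempered.

Let $\alpha$ be a discrete parameter of dimension $2n$ not containing $\mathbf1$. For both quadratic spaces $V$ of dimension $2n$ and discriminant character $\det\alpha$, the packet of $\alpha$ for $\Oo(V)$ is nonempty. Its members have nonzero lifts to $\Sp_{2n}(E)$, with parameter $(\alpha+\mathbf1)\otimes\det\alpha$.
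\end{enumerate}

\end{document}
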